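# The Exact Price of Stability of Weighted Congestion Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Price of Stability (PoS) of weighted congestion games with polynomial latencies of degree at most $d$, for every $d\ge1$. It equals $2$ for $d=1$ and $\Phi_d^{d+1}$ for $d\ge2$, where $\Phi_d$ is the positive root of $x^{d+1}=(x+1)^d$. From degree two on, it therefore coincides with the Price of Anarchy. The best previous lower bound, due to Christodoulou, Gairing, Giannakopoulos and Spirakis, was smaller by a factor of at least $2^{d+1}$. For $d\ge2$ our bound is already tight in acyclic networks. For $d=1$ and $d\ge6$ it also holds for correlated and coarse correlated equilibria.

We also determine the PoS of $\alpha$-approximate equilibria for $d\ge10$ and $1\le\alpha\le d-3\ln d$. It is $\Psi^{d+1}$, where $\alpha\Psi^{d+1}=(\Psi+1)^d$. The same construction gives games with no $(d-3\ln d)$-approximate pure equilibrium, which asymptotically matches the known existence of $d$-approximate ones.

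## 1 Introduction

The Price of Anarchy (PoA) [14] compares the worst equilibrium of a game with its social optimum. The Price of Stability (PoS) [2] makes the same comparison for the best equilibrium. A lower bound on the PoS is harder to prove, because the instance must exclude every good equilibrium.

For unweighted congestion games with polynomial latencies of degree $d$, the two measures are far apart. The PoA is $\Theta(d/\ln d)^{d+1}$ [1], whereas the PoS is $\Theta(d)$ [6], and equals $1+1/\sqrt3$ for affine latencies [5, 9].

For weighted games, Aland et al. [1] showed that the PoA is exactly $\Phi_d^{d+1}$, where $\Phi_d\sim d/\ln d$. Christodoulou, Gairing, Giannakopoulos and Spirakis [8] showed that here the PoS is exponential too. For $d\ge9$ they proved a lower bound of $(\beta_d\Phi_d)^{d+1}$, with $\beta_d\le1/2$ and $\beta_d\to1/2$, and they left the remaining gap open. For $d=9$, the known range was roughly $1.8\cdot10^3$ to $1.1\cdot10^7$. For affine latencies, Bilò [3] proved an upper bound of $2$, for which no matching instance was known.

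Approximate equilibria can be much cheaper. For $d\le\alpha\le d+1$, Caragiannis and Fanelli [4] (see also [12]) showed that there is always an $\alpha$-approximate pure equilibrium of cost at most $(d+1)/\alpha$ times the optimum, and they asked what happens for $\alpha<d$. In that range, [8] gives a lower bound of $\Omega((1+1/\alpha)^d/d)$. Moreover, $\alpha$-approximate pure equilibria can fail to exist for some $\alpha=\Omega(\sqrt d/\ln d)$ [7].

### 1.1 Our Results

Let $\Psi_{d,\alpha}$ be the positive root of $\alpha x^{d+1}=(x+1)^d$, so that $\Psi_{d,1}=\Phi_d$.

| Setting | Previous lower bound | Previous upper bound | Exact PoS (this paper) |
|---|---|---|---|
| $d=1$ | $1+1/\sqrt3$ [5, 9] | $2$ [3] | $2$ |
| $d\ge2$ | $(\beta_d\Phi_d)^{d+1}$ for $d\ge9$ [8] | $\Phi_d^{d+1}$ [1] | $\Phi_d^{d+1}$ |
| $\alpha$-approximate, $d\ge10$, $\alpha\le d-3\ln d$ | $\Omega((1+1/\alpha)^d/d)$ [8] | $\Phi_d^{d+1}$ [1] | $\Psi_{d,\alpha}^{d+1}$ |

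**General and Network Games.** Our main result, Theorem 3.1, is that the PoS equals the PoA for every $d\ge2$. The instances have a single mixed Nash equilibrium, which is pure. They can be realized in directed acyclic networks (Proposition 3.3).

**Affine Latencies and Correlated Equilibria.** Theorem 3.4 gives tight instances for $d=1$ and for $d\ge6$ that are solvable by iterated strict dominance. This settles the affine case. It also makes the correlated version of the bound in [8] tight on its whole range $d\ge9$.

**Approximate Equilibria.** Theorems 3.7 and 4.1 give the last row of the table. Since $\Psi_{d,\alpha}\sim d/\ln(\alpha d)$ for $\alpha\le d$, the approximate PoS is still $\Theta(d/\ln d)^{d+1}$ at $\alpha=d-3\ln d$. By [4], it is at most $1+1/d$ at $\alpha=d$. Corollary 3.9 raises the nonexistence bound of [7] to $d-3\ln d$.

We do not determine the correlated PoS for $2\le d\le5$, or the approximate PoS outside the stated range. The instances of Theorems 3.4 and 3.7 are not network games, and we do not address singleton games.

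**Our Techniques.** For Theorem 3.1 we take many copies of a worst-case PoA instance and add one heavy player, the *inspector*. She is drawn to the first copy that is not at its bad equilibrium, and her presence forces a player there to conform. One inspector serves all copies, so her cost is negligible. The gadget uses the mismatch between linear and quadratic latencies. Mismatches of this kind also underlie the known games without pure equilibria [7, 10, 13].

For Theorem 3.4 we build on the sliding window and the iterated dominance argument of [8]. We replace each player by a level of many players, and we choose how much load each level sends to each later one. The resulting *cascade* resembles spatial coupling in coding theory [15].

For Theorem 3.7 we use cascades as amplifiers, through which a very light player steers the inspectors. Simulating logic by players goes back to the circuit gadgets of [7, 16].

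## 2 Model and Notation

**Weighted Congestion Games.** There are finitely many players and resources. Player $i$ has a weight $w_i>0$ and a set of strategies, each a set of resources. In a profile $\mathbf s$, the load $x_e(\mathbf s)$ of resource $e$ is the total weight of its users, and player $i$ pays
$$C_i(\mathbf s)=\sum_{e\in s_i}c_e(x_e(\mathbf s)).$$
Each latency $c_e$ is a polynomial of degree at most $d$ with nonnegative coefficients. In a *network* game, the resources are the edges of a directed graph, and a player's strategies are all paths from her source to her sink.

**Equilibria.** Costs extend to mixed profiles by expectation. For $\alpha\ge1$, a mixed profile $\sigma$ is an *$\alpha$-equilibrium* if
$$C_i(s_i,\sigma_{-i})\le\alpha\,C_i(s_i',\sigma_{-i})$$
for every player $i$, every $s_i$ in the support of $\sigma_i$, and every strategy $s_i'$. This is the well-supported notion. For $\alpha=1$ it gives the mixed Nash equilibria, and for pure profiles it gives the usual $\alpha$-approximate pure equilibria. By Nash's theorem, an $\alpha$-equilibrium always exists.

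**Social Cost and Price of Stability.** The social cost is
$$C(\mathbf s)=\sum_iw_iC_i(\mathbf s)=\sum_ex_e(\mathbf s)\,c_e(x_e(\mathbf s)),$$
and $\mathrm{OPT}$ is its minimum. We write $\mathrm{PoS}_\alpha(d)$ for the supremum, over all games of degree at most $d$, of the least expected cost of an $\alpha$-equilibrium divided by $\mathrm{OPT}$. We put $\mathrm{PoS}(d)=\mathrm{PoS}_1(d)$.

We use two published upper bounds.

* Every mixed Nash equilibrium has expected cost at most $\Phi_d^{d+1}\,\mathrm{OPT}$ [1].
* For $d=1$, some pure Nash equilibrium has cost at most $2\,\mathrm{OPT}$ [3].

Finally, for $x>0$ we have $\alpha x^{d+1}<(x+1)^d$ if and only if $x<\Psi_{d,\alpha}$.

## 3 Lower Bounds

### 3.1 General Congestion Games

**Theorem 3.1.** *For every $d\ge2$, $\mathrm{PoS}(d)=\Phi_d^{d+1}$. More precisely, for every $\varepsilon>0$ there is a game of degree at most $d$ with exactly one mixed Nash equilibrium, which is pure and costs at least $(\Phi_d^{d+1}-\varepsilon)\,\mathrm{OPT}$.*

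The building block is a version of the PoA instance of Gairing and Schoppmann [11]. We state it for general $\alpha$, for use in Section 3.3.

**Lemma 3.2.** *Let $1\le x<\Psi_{d,\alpha}$ and $m\ge1$. There is a game $H$ with $m$ players of weight at least $1$, each having two strategies $s_i^*$ and $\tilde s_i$, such that*
$$C(\tilde{\mathbf s})=mx^{d+1},\qquad C(\mathbf s^*)=m-1+(x+1)^d.$$
*Moreover, there is $\delta\in(0,1)$ with the following property. If in a mixed profile $\sigma$ every player $i$ plays $s_i^*$ with probability less than $\delta$, then*
$$C_i(s_i^*,\sigma_{-i})>\alpha\,C_i(\tilde s_i,\sigma_{-i})\qquad\text{for all } i.$$

*Proof.* Player $i=1,\dots,m$ has weight $x^i$ and strategies $\tilde s_i=\{e_{i-1}\}$ and $s_i^*=\{e_i\}$. The latencies are
$$c_{e_j}(z)=x^{-j(d+1)}z^d\quad(0\le j<m),\qquad c_{e_m}(z)=x^{-m}(x+1)^d.$$
The two social costs follow by substitution. At $\tilde{\mathbf s}$, player $i$ pays $x^{-i}x^{d+1}$, and she would pay $x^{-i}(x+1)^d$ after deviating. So the required strict inequalities hold at $\tilde{\mathbf s}$, and by continuity they hold near it. ∎

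We write $\omega$ for the total weight in $H$, and $\Lambda\ge1$ for an upper bound on every player's cost in every profile of $H$.

*Proof of Theorem 3.1.* The upper bound is that of [1]. For the lower bound, take $H$ with $\alpha=1$ and form $n$ disjoint copies of it. Add an inspector of weight $W\ge\omega$. Set
$$K=4m\Lambda,\qquad b=K/W^2,\qquad 0<\rho<\min\{\delta,\;bW/2\}.$$

For each player $v$, say of weight $w$ and in copy $k$, create three resources:
$$
\begin{aligned}
c_{A_v}(z)&=a_vz,\qquad\text{where } a_v=b(2W+w)-\rho^k/w,\\
c_{B_v}(z)&=bz^2,\\
c_{D_v}(z)&=7K-a_vW-b(W+w)^2 .
\end{aligned}
$$
Since $1\le w\le W$, we have $0<a_v\le3bW$ and $b(W+w)^2\le4K$. Hence all coefficients are nonnegative.

Add $A_v$ to $s_v^*$, and add $B_v$ to $\tilde s_v$. The inspector can *inspect* any player $v$, by playing $\{D_v,B_v,A_v\}$. She can also *rest* on a private resource $D_0$ of constant latency $7K-\rho^{n+1}$.

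*The inspector's costs.* If she inspects $v$ and $v$ plays $\tilde s_v$, she pays $7K$. If $v$ plays $s_v^*$ instead, she pays
$$7K+a_vw-b(2Ww+w^2)=7K-\rho^k.$$
Let $u_v$ be the probability that $v$ plays $s_v^*$. Relative to $7K$, inspecting $v$ saves $\rho^ku_v$ in expectation, and resting saves $\rho^{n+1}$.

*The other players' costs.* Compare what $v$ would pay on $A_v$ under $s_v^*$ with what she would pay on $B_v$ under $\tilde s_v$. If she is not inspected, the difference is
$$a_vw-bw^2=w\,(2bW-\rho^k/w)>0.$$
If she is inspected, the difference is
$$a_v(W+w)-b(W+w)^2=(W+w)(bW-\rho^k/w)>K/2.$$
So the new resources always favour $\tilde s_v$. If $v$ is inspected with probability at least $1/m$, they favour it by more than $K/(2m)>\Lambda$. In that case $\tilde s_v$ is her only best response.

*Uniqueness.* Consider a mixed Nash equilibrium, and suppose that some $u_v$ is positive. Let $k$ be the first copy containing such a player. Some player of copy $k$ has $u_v\ge\delta$. Otherwise, by Lemma 3.2, everyone in that copy would strictly prefer $\tilde s_v$.

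The inspector can therefore save at least $\delta\rho^k>\rho^{k+1}$. Inspecting a later copy or resting saves at most $\rho^{k+1}$. Inspecting a player with $u_v=0$, in particular one in an earlier copy, saves nothing. So she inspects only players of copy $k$ that have $u_v>0$. One of them is inspected with probability at least $1/m$, and must then have $u_v=0$. This is a contradiction.

Thus every $v$ plays $\tilde s_v$, and the inspector's only best response is to rest. An equilibrium exists, so this profile is the unique one.

*Social cost.* The equilibrium costs at least $nmx^{d+1}$. Letting every $v$ play $s_v^*$ while the inspector rests gives
$$\mathrm{OPT}\le n\Bigl(m-1+(x+1)^d+\frac{3K\omega^2}{W}\Bigr)+7KW.$$
Take $W=\sqrt n$ and let $n\to\infty$. The resulting lower bound on the ratio tends to
$$\frac{mx^{d+1}}{m-1+(x+1)^d}.$$
Now let $m\to\infty$, and then $x\uparrow\Phi_d$. ∎

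#### 3.1.1 Network Games

**Proposition 3.3.** *Theorem 3.1 holds for network games on directed acyclic graphs.*

*Proof.* Represent each copy by a directed path with edges, in order,
$$e_0,\;B_1,f_1,A_1,\;e_1,\;B_2,f_2,A_2,\;e_2,\;\dots,\;B_m,f_m,A_m,\;e_m,$$
where the $f_i$ have zero latency. Every player gets a private source and a private sink.

The source of player $i$ has zero-latency edges to the tails of $e_{i-1}$ and $A_i$. Her sink has zero-latency edges from the heads of $B_i$ and $e_i$. She has exactly three paths: her two strategies, and the path through $e_{i-1},B_i,f_i,A_i,e_i$.

For each $v$, the inspector's source has the edge $D_v$ to the tail of $B_v$, and her sink has a zero-latency edge from the head of $A_v$. The edge $D_0$ joins her source directly to her sink. Her only additional paths enter at some $B_i$ and leave after some $A_j$ with $j>i$ in the same copy.

Each additional path contains all positive-latency edges of an intended path, and at least one more. It is therefore strictly dominated. The equilibria and the bound on $\mathrm{OPT}$ are unchanged. ∎

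### 3.2 Affine Latencies and Correlated Equilibria

The inspector needs a quadratic resource, and the argument above uses the independence of the players' choices. The next construction needs neither.

**Theorem 3.4.** *Let $P=2$ if $d=1$, and $P=\Phi_d^{d+1}$ if $d\ge6$. For every $\varepsilon>0$ there is a game of degree at most $d$ whose only coarse correlated equilibrium is a pure profile of cost at least $(P-\varepsilon)\,\mathrm{OPT}$. This profile is obtained by iterated elimination of strictly dominated strategies. Hence the PoS equals $P$ for mixed, correlated and coarse correlated equilibria.*

A *kernel* is a vector $\pi=(\pi_1,\dots,\pi_\mu)$ of positive rationals. Its *mass* is $x=\sum_j\pi_j$. For $u\in[0,1]^\mu$ put
$$X_j=x-\sum_{l<j}\pi_{j-l}\,u_l\in[0,x],$$
and define
$$Q(\pi)=\max_{u\in[0,1]^\mu}\;\sum_{j=1}^\mu\pi_j\bigl[u_j(X_j+1)^d+(1-u_j)X_j^d\bigr].\tag{1}$$

Fix a kernel, a common multiple $M\ge2$ of its denominators, a real $g\in[1,M)$, and an integer $T>\mu$. The *cascade* has levels $t=1,\dots,T$. Each level consists of $\nu=\max_j\pi_jM^j$ players, and those of level $t$ have weight $M^t$. Put $\lambda_t=(g/M)^t$.

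For each level $t>\mu$, create one resource for every choice of

* an *owner* in level $t$, and
* sets $U_1,\dots,U_\mu$ of *visitors*, where $U_j$ consists of $\pi_jM^j$ players of level $t-j$.

Its latency is
$$\frac{\lambda_t}{R}\Bigl(\frac z{M^t}\Bigr)^d,\qquad\text{where } R=\prod_{j=1}^{\mu}\binom{\nu}{\pi_jM^j}$$
is the number of resources per owner. Its visitors have total weight $xM^t$.

A player's strategy *on* consists of all resources she visits. If her level exceeds $\mu$, her strategy *off* consists of all resources she owns. (A resource of latency zero can be added to keep strategies nonempty.) In the first $\mu$ levels, *off* is either absent or uses resources outside the cascade.

**Lemma 3.5.** *Consider a player of level $t$.*

*(a) If $t>\mu$, then off costs her $\lambda_t(x+1)^d$ when all lower levels are on, and $\lambda_t$ when they are all off.*

*(b) Whatever the others do, on costs her at most $\lambda_tg^\mu\,(Q(\pi)+\varepsilon_M)$, where $\varepsilon_M=dx(x+1)^{d-1}\sqrt{x/M}$.*

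*Proof.* For (a), each of her $R$ resources has load $(x+1)M^t$ in the first case and $M^t$ in the second.

For (b), fix a pure profile in which she is on. Let $u_l$ be the fraction of level $t+l$ that is off, with $u_l=0$ if $t+l>T$. Fix $j\le\mu$ with $\mu<t+j\le T$. She visits exactly $R\pi_jM^j$ resources owned in level $t+j$. Pick one of them uniformly at random. Its owner and its sets $U_1,\dots,U_{j-1}$ are then uniform and independent.

Let $\xi$ be the indicator that the owner is off, and put
$$Z=x-\sum_{l<j}M^{-(j-l)}\,\bigl|\{\text{players of }U_{j-l}\text{ that are off}\}\bigr|.$$
The load on the resource is at most $(Z+\xi)M^{t+j}$. We have $Z\in[0,x]$, $\mathbb EZ=X_j$ and $\mathbb E\xi=u_j$. A hypergeometric variable has variance at most its sample size, so
$$\operatorname{Var}Z\le\sum_lM^{-2l}\pi_lM^l\le x/M.$$
The function $z^d$ is $d(x+1)^{d-1}$-Lipschitz on $[0,x+1]$. Therefore
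$$\mathbb E(Z+\xi)^d\le u_j(X_j+1)^d+(1-u_j)X_j^d+d(x+1)^{d-1}\sqrt{x/M}.$$
These resources cost her at most
$$\pi_jM^j\lambda_{t+j}\,\mathbb E(Z+\xi)^d=\lambda_tg^j\pi_j\,\mathbb E(Z+\xi)^d.$$
Sum over $j$. All terms of (1) are nonnegative, so any missing values of $j$ only lower the total. ∎

It remains to find good kernels. The next lemma is proved in Appendix A.1, and its part (c) is needed in Section 3.3.

**Lemma 3.6.**

*(a) For $d=1$ there are kernels with $Q(\pi)<(x+1)^d$ and mass $x$ arbitrarily close to $\sqrt2$.*

*(b) For $d\ge6$ there are kernels with $Q(\pi)<(x+1)^d$ and mass $x$ arbitrarily close to $\Phi_d$.*

*(c) For $d\ge10$ and $1\le\alpha\le d-3\ln d$ there is a kernel with $\alpha\,(\alpha+Q(\pi))<(x+1)^d$.*

*Proof of Theorem 3.4.* Take a kernel from Lemma 3.6(a) or (b). Let $g=1$, and take $M$ so large that $Q(\pi)+\varepsilon_M<(x+1)^d$. Give the first $\mu$ levels only the strategy *on*.

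By Lemma 3.5, once all lower levels are on, *on* strictly dominates *off* in level $t$. So iterated elimination leaves only the all-on profile. Suppose that in a coarse correlated equilibrium some player were off with positive probability. Such a player in the lowest possible level would gain by always playing *on*, a contradiction.

In the all-on profile, the resources owned in each level $t>\mu$ contribute $\nu x^{d+1}$ to the social cost. Now let all levels above $\mu$ be off. The contribution is then $\nu$ for $t>2\mu$, and at most $\nu(x+1)^{d+1}$ for $\mu<t\le2\mu$. The equilibrium cost divided by $\mathrm{OPT}$ is thus at least
$$\frac{(T-\mu)\,x^{d+1}}{T+\mu(x+1)^{d+1}},$$
which tends to $x^{d+1}$ as $T\to\infty$. By Lemma 3.6, $x^{d+1}$ can be taken arbitrarily close to $P$.

The matching upper bounds are those of [3] and [1], since every Nash equilibrium is a correlated equilibrium. ∎

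### 3.3 Approximate Equilibria

Throughout this subsection, $d\ge10$ and $1\le\alpha\le d-3\ln d$. Since $\alpha2^{d+1}<3^d$, we have $\Psi_{d,\alpha}>2$.

**Theorem 3.7.** *For every $\varepsilon>0$ there is a game of degree at most $d$ with exactly one $\alpha$-equilibrium, which is pure and costs at least $(\Psi_{d,\alpha}^{d+1}-\varepsilon)\,\mathrm{OPT}$.*

The inspector of Section 3.1 reacts to tiny cost differences, which an $\alpha$-equilibrium can ignore. We magnify them with the following device, constructed in Appendix A.2. The implied constants depend only on $d$ and $\alpha$.

**Lemma 3.8 (Amplifier).** *There are constants $M>g>1$ and $T_0$ such that the following holds for all $Y,\theta>0$ and all integers $T\ge T_0$. There is a system of resources and of players with strategies on and off, together with a weight $p=O(YM^{-T})$. Two of its resources are open to outsiders: the input, to one outsider of weight $p$, and the output, to outsiders of total weight at most $Y$. The system has these properties.*

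*(i) The output has latency $\theta z/Y$. The latency of the input is always $O(\theta(M/g)^T)$.*

*(ii) Consider any $\alpha$-equilibrium. If the outsider uses the input with probability $1$, then all players of the system are on, and they put load at least $Y$ on the output. If she uses it with probability $0$, then they are all off, and they put no load on the output.*

*(iii) When all players of the system are off, its resources other than the output contribute $O(Y\theta)$ to the social cost.*

*Proof of Theorem 3.7.* Take $n=2^L-1$ copies of the game $H$ of Lemma 3.2. Label the *positions* $1,\dots,n+1$ by distinct strings of $L$ bits. For parameters $W\ge\omega$, $\eta\in(0,1]$ and $T$, set
$$K=2\alpha\Lambda,\qquad r=\bigl\lceil(M/\sqrt g)^T\bigr\rceil,\qquad\theta=\frac{4\alpha K}r,\qquad Y=4\alpha LrW.$$

Create $2L$ amplifiers with these values of $Y,\theta,T$, one for each coordinate and bit value. An amplifier *agrees* with position $k$ if the label of $k$ has that value in that coordinate.

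By Lemma 3.8, $p=O(LWg^{-T/2})$, and every input has latency $O(Kg^{-T/2})$. Both tend to zero as $T\to\infty$. Fix $T$ so large that
$$L\cdot(\text{largest possible input latency})+\frac{n\eta p}{\delta}\le\eta\,(4\alpha)^{-(n+1)}.\tag{2}$$
In particular, $p\le1$.

For each copy $k$, create a *sensor* $q_k$ of latency $\eta z/\delta$, and resources $A_{k,1},\dots,A_{k,r}$ of latency $Kz/(rW)$. Add all of them to $s_v^*$ for every player $v$ of copy $k$. Then add the following players, each with one strategy per position $k$.

* A *pointer* of weight $p$. Her strategy $k$ consists of a private resource of constant latency $\eta(4\alpha)^{-k}$, the sensors $q_1,\dots,q_{k-1}$, and the inputs of the $L$ amplifiers that disagree with $k$.
* *Inspectors* $j=1,\dots,r$, each of weight $W$. Strategy $k$ of inspector $j$ consists of the outputs of the $L$ amplifiers that agree with $k$, together with $A_{k,j}$ if $k\le n$.

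The inspectors have total weight $rW\le Y$, so Lemma 3.8 applies.

Consider an $\alpha$-equilibrium. Let $k$ be the first copy in which some $v$ plays $s_v^*$ with positive probability, and let $k=n+1$ if there is none. We have only made the strategies $s_v^*$ more expensive. So if $k\le n$, Lemma 3.2 shows that some player of copy $k$ plays $s_v^*$ with probability at least $\delta$.

*The pointer plays $k$.* By (2), strategy $k$ costs her at most $2\eta(4\alpha)^{-k}$. An earlier strategy costs at least $4\alpha\cdot\eta(4\alpha)^{-k}$. A later one contains $q_k$, so its expected cost is at least $\eta\ge4\alpha\cdot\eta(4\alpha)^{-k}$. Every other strategy is thus at least $2\alpha$ times as expensive.

*Every inspector plays $k$.* By Lemma 3.8(ii), the amplifiers that agree with $k$ are off, and the others are on. Strategy $k$ costs an inspector at most
$$\frac{K(W+\omega)}{rW}+L\,\frac{\theta rW}{Y}\le\frac\theta{2\alpha}+\frac\theta{4\alpha}<\frac\theta\alpha.$$
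Any other strategy contains the output of an amplifier that is on, and so costs at least $\theta$.

*We have $k=n+1$.* Otherwise each $A_{k,j}$ carries an inspector. For every $v$ in copy $k$, the strategy $s_v^*$ then costs at least $K>\alpha\Lambda$, while $\tilde s_v$ costs at most $\Lambda$. This contradicts the choice of $k$.

Every player's strategy is now determined and pure. So the $\alpha$-equilibrium is unique, and it costs at least $nmx^{d+1}$.

To bound $\mathrm{OPT}$, let every $v$ play $s_v^*$ and let all amplifiers be off. Put the pointer at position $1$ and the inspectors at position $n+1$. The original resources contribute $n(m-1+(x+1)^d)$. The sensors, the resources $A_{k,j}$, the outputs, the rest of the amplifiers, and the pointer's private resource contribute at most
$$\frac{n\eta\omega^2}\delta+\frac{nK\omega^2}W+KW+O(L^2KW)+1,$$
in that order. For fixed $H$, with $\eta=1/n$ and $W=\sqrt n$, this is $o(n)$. Let $n\to\infty$, then $m\to\infty$, and then $x\uparrow\Psi_{d,\alpha}$. ∎

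**Corollary 3.9.** *For every $d\ge10$ there is a weighted congestion game of degree at most $d$ with no $(d-3\ln d)$-approximate pure Nash equilibrium.*

*Proof.* Use the construction above with $\alpha=d-3\ln d$ and $n=L=1$. Replace $H$ by a single player of weight $1$, for whom $s^*$ costs $0$ and $\tilde s$ costs $1$. Put $\Lambda=\omega=\delta=1$.

In a pure profile, if she plays $s^*$ then she does so with probability $\delta=1$. The three steps above therefore apply to any pure $\alpha$-equilibrium. They show that she plays $\tilde s$ and that the inspectors are at position $2$.

Deviating to $s^*$ then costs her at most $2\eta+K/W$. For small $\eta$ and large $W$ this is less than $1/\alpha$, a contradiction. ∎

## 4 Upper Bounds

For exact equilibria, the matching upper bounds were quoted in Section 2. For approximate equilibria we need a new one.

**Theorem 4.1.** *Let $d\ge10$ and $1\le\alpha\le d$. Every game of degree at most $d$ has an $\alpha$-equilibrium of expected cost at most $\Psi_{d,\alpha}^{d+1}\,\mathrm{OPT}$. Consequently,*
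$$\mathrm{PoS}_\alpha(d)=\Psi_{d,\alpha}^{d+1}\qquad\text{for }1\le\alpha\le d-3\ln d.$$

The proof uses a variant of the inequality behind the PoA bound of [1]. It is proved in Appendix B.

**Lemma 4.2.** *For such $d$ and $\alpha$, write $\Psi=\Psi_{d,\alpha}$ and put*
$$\gamma=\frac{d\,\Psi}{(d+1)(\Psi+1)},\qquad\kappa=(1-\gamma)\Psi^{d+1}.$$
*Then every latency $c$ of degree at most $d$ satisfies, for all $x,y\ge0$,*
$$y\max\{c(x),\;c(x+y)/\alpha\}\le\kappa\,yc(y)+\gamma\,xc(x).$$

*Proof of Theorem 4.1.* Let $\mathbf s^*$ be optimal. Consider the finite game in which the cost of player $i$ is divided by $\alpha$ whenever she plays $s_i^*$. Let $\sigma$ be a mixed Nash equilibrium of that game. Costs have been reduced by a factor of at most $\alpha$, so $\sigma$ is an $\alpha$-equilibrium of the original game.

Every $s_i\ne s_i^*$ in the support of $\sigma_i$ satisfies $C_i(s_i,\sigma_{-i})\le C_i(s_i^*,\sigma_{-i})/\alpha$. By independence, for $\mathbf s\sim\sigma$,
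$$\mathbb E\,C_i(\mathbf s)\le\mathbb E\Bigl[\mathbf 1_{s_i=s_i^*}\,C_i(\mathbf s)+\mathbf 1_{s_i\ne s_i^*}\,C_i(s_i^*,\mathbf s_{-i})/\alpha\Bigr].$$
Write $x_e=x_e(\mathbf s)$ and $y_e=x_e(\mathbf s^*)$. The expression in brackets is at most
$$\sum_{e\in s_i^*}\max\{c_e(x_e),\;c_e(x_e+y_e)/\alpha\}.$$
Multiply by $w_i$, sum over $i$, and apply Lemma 4.2 to each resource. This gives
$$\mathbb E\,C(\mathbf s)\le\kappa\,\mathrm{OPT}+\gamma\,\mathbb E\,C(\mathbf s).$$
Since $\gamma<1$, we obtain $\mathbb E\,C(\mathbf s)\le\Psi^{d+1}\,\mathrm{OPT}$. Theorem 3.7 supplies the matching lower bound. ∎

## Appendix A. Lower Bound Proofs

### A.1 Proof of Lemma 3.6

**Geometric kernels.** For (a) and (b) we bound (1) by a standard verification argument from optimal control. Let $y>0$ be rational. Suppose that a polynomial $V$ satisfies, for all $X\in[0,y]$ and $u\in[0,1]$,
$$y\bigl[u(X+1)^d+(1-u)X^d\bigr]+V'(X)\bigl(y(1-u)-X\bigr)\le V(X).\tag{3}$$

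For rational $h\in(0,1)$, put $q=1-h$ and $\pi_j=yhq^{j-1}$ for $j\le\mu$. This kernel has mass $x=y(1-q^\mu)$. We claim that
$$Q(\pi)\le V(y)+O(h),\tag{4}$$
with a constant independent of $\mu$.

Given $u\in[0,1]^\mu$, extend it by zeros to an infinite sequence. Define
$$\bar X_1=y,\qquad\bar X_{j+1}=\bar X_j+h\bigl(y(1-u_j)-\bar X_j\bigr).$$
Then $\bar X_j\in[0,y]$ for all $j$. For $j\le\mu$, induction gives
$$\bar X_j=y-\sum_{l<j}\pi_{j-l}u_l\ge X_j.$$
Let $f_j=y[u_j(\bar X_j+1)^d+(1-u_j)\bar X_j^d]\ge0$. By (3) and Taylor's formula,
$$hf_j\le hV(\bar X_j)-V'(\bar X_j)(\bar X_{j+1}-\bar X_j)=V(\bar X_j)-qV(\bar X_{j+1})+O(h^2).$$
Multiply by $q^{j-1}$ and sum over all $j\ge1$. The left side is at least the sum in (1). The right side telescopes to $V(y)+O(h)$. This proves (4).

If moreover $V(y)<(y+1)^d$, then taking $h$ small and then $\mu$ large gives $Q(\pi)<(x+1)^d$, with $x$ arbitrarily close to $y$.

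**Part (a).** Let $y<\sqrt2$ and $V(X)=y+yX/2$. The left side of (3) equals
$$\frac{yX}2+\frac{y^2}2+u\Bigl(y-\frac{y^2}2\Bigr).$$
As $y\le2$, this is largest at $u=1$, where it equals $V(X)$. Also $V(y)=y+y^2/2<y+1$. Let $y\uparrow\sqrt2$.

**Part (b).** We first show that $\Phi_d<1+d/2$ for $d\ge6$. With $a=1+d/2$, this is equivalent to $(1+1/a)^d<a$. For $d=6,7,8$ it reads
$$(5/4)^6<4,\qquad(11/9)^7<9/2,\qquad(6/5)^8<5,$$
and all three hold. For $d\ge9$, multiply by $(1+1/a)^2$ to get the equivalent inequality $(1+1/a)^{2a}<a+2+1/a$. It holds because $e^2<7.5\le a+2$.

Since $(1+1/\Phi_d)^d=\Phi_d$, every rational $y<\Phi_d$ close enough to $\Phi_d$ satisfies
$$(1+1/y)^d\le1+d/2.\tag{5}$$
For such $y$, put
$$\Delta(X)=(X+1)^d-X^d,\qquad V(X)=y^{d+1}-\int_X^y\Delta(z)\,dz.$$
Then $V(y)=y^{d+1}<(y+1)^d$. The left side of (3) equals $yX^d+(y-X)\Delta(X)$, independently of $u$. So we must show that
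$$F(X)=V(X)-yX^d-(y-X)\Delta(X)\ge0\qquad\text{on }[0,y].$$
We have $F(y)=0$ and
$$F'(X)=2(X+1)^d-(d+2)X^d-d(y-X)(X+1)^{d-1}.$$
With $\tau=X/(X+1)$, this becomes
$$\frac{F'(X)}{(X+1)^{d-1}}=2-dy+(d+2)(\tau+\tau^2+\dots+\tau^{d-1}).$$
The right side increases with $X$. By (5), $F'(y)=2(y+1)^d-(d+2)y^d\le0$. Hence $F'\le0$ on $[0,y]$, and so $F\ge0$ there.

**Part (c).** Take the uniform kernel $\pi_j=x/\mu$, and define $X_{\mu+1}\ge0$ by the same formula as the other $X_j$. Then $\pi_ju_j=X_j-X_{j+1}$. The terms $\pi_ju_j(X_j+1)^d$ thus form a Riemann sum, of mesh at most $x/\mu$, over a subinterval of $[0,x]$. The other terms of (1) add up to at most $x^{d+1}$. Therefore
$$Q(\pi)\le\frac{(x+1)^{d+1}}{d+1}+x^{d+1}+O(1/\mu).$$

Consider $x=d^{3/d}-1$. Then $(x+1)^d=d^3$, and $x\le1$ because $d\ge10$. With $\zeta=3\ln d/d$ we have
$$\alpha(x+1)\le d(1-\zeta)e^\zeta\le d.$$
As $\alpha\le d-1$, we also have $\alpha(\alpha+1)<d^3/(d+1)$. Hence
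$$\alpha\Bigl(\alpha+x^{d+1}+\frac{(x+1)^{d+1}}{d+1}\Bigr)\le\alpha(\alpha+1)+\frac{d}{d+1}\,d^3<d^3=(x+1)^d.$$
The inequality is strict, so it persists for a nearby rational $x$. Taking $\mu$ large finishes the proof. ∎

### A.2 Proof of Lemma 3.8

Take the kernel of Lemma 3.6(c). Choose $M$ large, then $g>1$ close to $1$ and $\alpha'>\alpha$ close to $\alpha$, so that
$$\alpha(\alpha'+Q')<(x+1)^d,\qquad\text{where }Q'=g^\mu(Q(\pi)+\varepsilon_M).\tag{6}$$
Let $T_0=\mu+1$, and let $S$ be the total weight of the first $\mu$ levels. Modify the cascade in three ways.

* Add to the strategy *on* of each player of level $t$ a private resource of constant latency $\alpha'\lambda_t$.
* Let the strategy *off* in the first $\mu$ levels consist of the input alone. The input has latency $\lambda_\mu z/S$.
* Add the output to the strategy *on* of every player of level $T$. The output has latency $\theta_0z/Y_0$, where $Y_0=M^T$ and $\theta_0=Q'\lambda_T/(\nu+1)$.

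Put $p_0=S(x+1)^d\lambda_1/\lambda_\mu$. We first prove the lemma with $(Y_0,\theta_0,p_0)$ in place of $(Y,\theta,p)$.

In every profile, *on* costs a player of level $t$ between $\alpha'\lambda_t$ and $(\alpha'+Q')\lambda_t$. For $t<T$ this follows from Lemma 3.5(b). Players of level $T$ visit no cascade resource, and the output has load at most $(\nu+1)Y_0$, so the bound holds for them too.

Suppose that the outsider uses the input. For $t\le\mu$, *off* costs at least $\lambda_1(x+1)^d\ge\lambda_t(x+1)^d$. For $t>\mu$, it costs $\lambda_t(x+1)^d$ once all lower levels are on. By (6), this is more than $\alpha$ times the cost of *on*. By induction on $t$, every player is on. Level $T$ then puts load $\nu Y_0\ge Y_0$ on the output.

Suppose that the outsider does not use the input. For $t\le\mu$, *off* costs at most $\lambda_\mu\le\lambda_t$. For $t>\mu$, it costs $\lambda_t$ once all lower levels are off. Since $\alpha'>\alpha$, induction shows that every player is off. This proves (ii).

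The weight $p_0$ and the largest possible latency of the input do not depend on $T$, while $\theta_0=\Theta((g/M)^T)$. This gives (i) and $p_0=O(Y_0M^{-T})$.

When all players are off, the resources other than the output contribute
$$O(1)+\sum_{t=\mu+1}^T\nu g^t=O(g^T)=O(Y_0\theta_0),$$
which is (iii).

For general $Y$ and $\theta$, multiply all weights, including $p_0$, by $Y/Y_0$. Replace each latency $c(z)$ by $(\theta/\theta_0)\,c(zY_0/Y)$. This multiplies all players' costs by the same factor and preserves (i)–(iii). ∎

## Appendix B. Upper Bound Proofs

*Proof of Lemma 4.2.* We treat the two terms of the maximum separately. The case $y=0$ is trivial. By linearity and homogeneity, it suffices to take $c(z)=z^j$ with $0\le j\le d$, and $y=1$. So we need
$$(x+1)^j/\alpha\le\kappa+\gamma x^{j+1}\qquad\text{and}\qquad x^j\le\kappa+\gamma x^{j+1}.$$

*First inequality.* The function $t\mapsto(1+t^{1/(d+1)})^d/\alpha$ is concave, being a nonnegative combination of powers of $t$ with exponents in $[0,1)$. Its tangent at $t=\Psi^{d+1}$ is $\kappa+\gamma t$. This gives the case $j=d$.

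Let $j<d$. If $x\le1$, use $(x+1)^j\le(x+1)^d$ and $x^{d+1}\le x^{j+1}$. If $x\ge1$, divide the case $j=d$ by $x^{d-j}$ and use $(x+1)^j\le(x+1)^d/x^{d-j}$.

*Second inequality.* It is clear when $x\ge1/\gamma$. Since $\alpha\le d$ and $d\ge10$, we have $\alpha2^{d+1}<3^d$, and so $\Psi>2$. It follows that
$$\gamma\ge\frac{2d}{3(d+1)}\qquad\text{and}\qquad\kappa\ge\frac{\Psi^{d+1}}{\Psi+1}\ge\frac{2^{d+1}}3.$$
For $x<1/\gamma$ we therefore get
$$x^j\le\gamma^{-d}\le e\,(3/2)^d\le2^{d+1}/3\le\kappa.\qquad∎$$
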